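\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\ba}{\boldsymbol{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tp}{\mathrm{top}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{construction}[lemma]{Construction}
\newtheorem{example}[lemma]{Example}

\begin{document}

\title[Block plans and real multi-nodal hypersurfaces]{Block plans and
enumeration of real multi-nodal hypersurfaces in arbitrary projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth real projective variety of dimension $n\ge2$ with a real
point, and let $L$ be an ample line bundle. We prove that the count of
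$\delta$-nodal hypersurfaces in $|L^d|$ through real points is asymptotically
maximal: for suitable points, the proportion of solutions which are real, with
real nodes, tends to $1$ as $d\to\infty$. The estimate is uniform in $\delta$
and gives $\big((1+o(1))(n+1)L^nd^n\big)^\delta/\delta!$ real solutions for all
$\delta=o(d^n)$.

For $n\ge3$ we also find the asymptotic range of the real counts: every
proportion between $0$ and $1$ occurs.

When $\delta$ is a fixed fraction $\alpha\in(0,1)$ of $\dim|L^d|$, we show that
the real and complex counts in $\PP^n$ have exponential growth rates. These are
positive concave functions of $\alpha$, and they bound the growth rates on every
$X$ from below.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth, geometrically connected real projective variety of
dimension $n\ge2$ with $X(\R)\neq\emptyset$. Let $L$ be an ample real line
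bundle, and put $h(d)=h^0(X,L^d)$. We call a hypersurface in $|L^d|$
\emph{$\delta$-nodal} if its singular points are exactly $\delta$ nodes, and
these impose independent conditions on $|L^d|$. The second requirement is
automatic for $d\gg\delta$. Such hypersurfaces form a smooth family of
codimension $\delta$, so finitely many of them pass through a generic
configuration $\bw$ of $h(d)-1-\delta$ points. This leads to two problems.
\begin{enumerate}
\item[(C)] How large is the number $N^X_{\delta,\C}(d)$ of these hypersurfaces?
\item[(R)] For real $\bw$, let $N^X_{\delta,\R}(d,\bw)$ count those which are
real and have only real nodes. Which values does this number take, and how large
is its maximum $N^X_{\delta,\R}(d)$?
\end{enumerate}
For $\delta=1$ and large $d$, the answer to (C) is the degree of the
discriminant,
$$D(d)=c_n(J^1L^d)=(n+1)L^nd^n+O(d^{n-1}),$$
where $J^1$ denotes the bundle of $1$-jets and $L^n$ the self-intersection
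number. For $X=\PP^n$ this is $(n+1)(d-1)^n$.

Problem (R) was posed for surfaces in $\PP^3$ by H.~Markwig, T.~Markwig, Shaw and
Shustin \cite{MMSS}, following the uninodal case \cite{MMS}. Using tropical floor
plans, they showed that for fixed $\delta$ the proportion of real solutions can
asymptotically be as large as $(3/8)^\delta$. In $\PP^1\times\PP^2$ and
$\PP^1\times\PP^1\times\PP^1$ they reached $(11/24)^\delta$ and $(5/12)^\delta$.
Sinichkin \cite{Si} obtained a positive proportion in every $\PP^n$. For plane
curves more is known: by results of Kharlamov and Bertrand presented in
\cite{MMSS}, all solutions can be real if $\delta=1$, and asymptotically all can
be real for any fixed $\delta$. All of this work concerns toric varieties.

Our first main result says that one real point of $X$ suffices to make
asymptotically all solutions real. Throughout, we write
$$\eta=(\delta/d^n)^{1/(n+1)},$$
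and we fix a nonempty subset $U\subset X(\R)$, open in the classical topology.

\begin{theorem}\label{thm-max}
There are constants $c,C>0$, depending only on $X$, $L$ and $U$, such that for
all $d$ and $\delta$ with $1\le\delta\le cd^n$ some generic configuration
$\bw\subset U$ satisfies
$$(1-C\eta)^\delta\,\frac{D(d)^\delta}{\delta!}\;\le\;N^X_{\delta,\R}(d,\bw)
\;\le\;N^X_{\delta,\C}(d)\;\le\;\frac{D(d)^\delta}{\delta!}.$$
In particular, $N^X_{\delta,\R}(d)/N^X_{\delta,\C}(d)\to1$ as $d\to\infty$ if
$\delta$ is fixed, or more generally if $\delta=o(d^{n/(n+2)})$.
\end{theorem}

Thus the three proportions from \cite{MMSS} can be replaced by $1$ along every ray
of ample classes, and the same holds on abelian varieties or varieties of general
type. For $\delta=1$ we get Lefschetz pencils on $X$ in which asymptotically all
of the $D(d)$ critical points are real. By contrast, the expected number of real
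critical points of a random real pencil has order $d^{n/2}$ \cite{An1}.

Our second result determines the asymptotic range in (R). It shows in particular
that, from dimension three on, no lower bound comparable to the complex count
holds for all real configurations.

\begin{theorem}\label{thm-range}
Let $n\ge3$. There are constants $c,C>0$ such that for all $1\le\delta\le cd^n$
and all $\rho\in[0,1]$ some generic configuration $\bw\subset U$ satisfies
$$\left|\frac{N^X_{\delta,\R}(d,\bw)}{N^X_{\delta,\C}(d)}-\rho\right|\le C\delta\eta .$$
The same estimate holds if real hypersurfaces with non-real nodes are counted too.
\end{theorem}

The hypothesis $n\ge3$ is needed. A generic real pencil of plane curves with $b$
real base points has at least $b-1$ real singular members, by the Euler
characteristic argument in \cite[Section 2.1]{MMSS}.

Our third result treats numbers of nodes proportional to $h(d)$. Note that
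independence of the nodes forces $\delta<h(d)$.

\begin{theorem}\label{thm-density}
For $\K=\R$ or $\C$ there is a concave function $\sigma_\K:(0,1)\to(0,\infty)$,
depending only on $n$, with the following property. For all $X$ and $L$, and all
integers $\delta_d$ with $\delta_d/h(d)\to\alpha\in(0,1)$,
$$\sigma_\K(\alpha)\le\liminf_{d\to\infty}\frac{\log N^X_{\delta_d,\K}(d)}{h(d)}
\le\limsup_{d\to\infty}\frac{\log N^X_{\delta_d,\K}(d)}{h(d)}
\le\alpha\log\frac{e\,(n+1)!}{\alpha}.$$
For $(X,L)=(\PP^n,\mathcal O(1))$ the limit exists and equals $\sigma_\K(\alpha)$.
As $\alpha\to0$, the outer terms differ by $O(\alpha^{1+1/(n+1)})$.
\end{theorem}

These results are asymptotic. We do not decide whether
$N^X_{\delta,\R}(d)=N^X_{\delta,\C}(d)$ holds exactly for $d\gg\delta$, nor
whether $\sigma_\R=\sigma_\C$.

Our approach is the following. We construct a complete intersection $Z\subset X$
of $n$ hypersurfaces in $|L^k|$ whose $k^nL^n$ points are all real. Sections of
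$L^d$ have independent jets of order $m\approx d/k$ at these points. Near each
point of $Z$ we place a very small copy of a configuration which defines a pencil
of degree $m$ in $\PP^n$. A choice of $\delta$ points of $Z$, and of a singular
member of the pencil at each of them, then lifts to a $\delta$-nodal hypersurface
in $X$. We call such choices \emph{block plans}; they take over the role played
by floor plans in \cite{MMSS}. Their number is
$$\binom{k^nL^n}{\delta}\big((n+1)(m-1)^n\big)^\delta\approx\frac{D(d)^\delta}{\delta!}.$$
So block plans account for almost all complex solutions when $\delta\eta$ is
small, and we can read off which of these are real.

The insertion of an affine hypersurface at an ordinary multiple point is a form
of Viro's patchworking \cite{Vi}, extended to singular hypersurfaces by Shustin
\cite{Sh}; Ciliberto and Galati \cite{CG} use it for nodal surfaces in $\PP^3$.
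Gayet and Welschinger \cite{GW} and Ancona \cite{An2} transplant many copies of a
local model into an arbitrary real variety, in order to obtain hypersurfaces with
many components. For the sharp constant we need the local models to use up almost
all of $H^0(X,L^d)$, and this is the purpose of $Z$. Its construction rests on
Scheiderer's idea \cite{Sch} for finding totally real divisors on a curve.

Section \ref{sec-special} provides the local models in $\PP^n$. Section
\ref{sec-prelim} collects facts on point conditions and constructs $Z$. In
Section \ref{sec-plans} we define block plans and lift them to hypersurfaces.
The three theorems are proved in Section \ref{sec-asympt} by counting block plans.

\section{Real nodal hypersurfaces in projective space: special constructions}
\label{sec-special}

\subsection{Pencils}
As in \cite[Lemma 2.2]{MMSS}, we use sums of polynomials in one variable. We
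insert one such sum at each of the $n+1$ singular points of a Fermat pencil.

\begin{lemma}\label{lem-pencil}
Let $m\ge2$ and $0\le r\le m-1$ with $r\equiv m-1\bmod2$. If $n=2$, assume that
$r=m-1$. Then there are $\binom{m+n}{n}-2$ real points in $\PP^n$ such that the
hypersurfaces of degree $m$ through them form a pencil which meets the
discriminant transversally in $(n+1)(m-1)^n$ uninodal hypersurfaces, exactly
$(n+1)r^n$ of them real.
\end{lemma}

\begin{proof}
Let $n=2$. Kharlamov's construction \cite[Lemma 2.1 and its proof]{MMSS} gives a
real pencil with $3(m-1)^2$ real uninodal members and $m^2$ distinct real base
points. The discriminant has degree $3(m-1)^2$, so the intersection is
transversal. The pencil consists of all curves of degree $m$ through its base
points, and we select a maximal independent subset of these.

Let $n\ge3$. Choose a real polynomial $q(z)=z^m+\sum_{l=1}^{m-1}c_lz^l$ whose
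derivative has $m-1$ distinct roots, exactly $r$ of them real. Choose distinct
$t_0,\dots,t_n\in\R$ and put $a_j=\prod_{i\ne j}(t_j-t_i)^{-1}$, so that
$\sum a_j=\sum a_jt_j=0$. For small real $\eps\ne0$ consider the pencil
$$F_t=\sum_{j=0}^na_j(t-t_j)G_j,\qquad
G_j=x_j^m+\sum_{i\ne j}\sum_{l=1}^{m-1}c_l\,x_j^l(\eps x_i)^{m-l}.$$
Fix $i$, and substitute $x_i=1$, $x_j=\eps y_j$ for $j\ne i$, and
$t=t_i+\eps^m\tau$. Then $G_i=1+O(\eps)$ and $G_j=\eps^m(q(y_j)+O(\eps))$, so
$$\eps^{-m}F_t=a_i\tau+\sum_{j\ne i}a_j(t_i-t_j)q(y_j)+O(\eps).$$
At $\eps=0$, this function and its $y$-derivatives have $(m-1)^n$ common zeros
$(\tau,y)$. They are nondegenerate, and exactly $r^n$ of them are real. Letting
$i$ vary, we obtain for small $\eps$ a total of $(n+1)(m-1)^n$ distinct
nondegenerate solutions $(t,x)$ of $F_t=dF_t=0$, of which $(n+1)r^n$ are real.

Replace the pencil by a generic real pencil close to it. These solutions persist.
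A generic pencil meets the discriminant transversally in $(n+1)(m-1)^n$ uninodal
members, so we have found all of them.

At $\eps=0$, the generators of the pencil meet transversally at $(1:\dots:1)$.
Hence the base locus of our generic pencil has a real point. It is a smooth
complete intersection of positive dimension, so it is connected and its real
points are Zariski dense. The forms of degree $m$ vanishing at these points are
therefore exactly the members of the pencil. Again we select a maximal independent
subset.
\end{proof}

\subsection{Hypersurfaces with many nodes}
The next lemma is used only for Theorem \ref{thm-density}. Hypersurfaces with
$m^n/n!+O(m^{n-1})$ independent nodes are due to Shustin and Westenberger
\cite{SW}, and over $\R$ to Westenberger \cite{We}. We give a direct patchworking
proof of the version we need.

\begin{lemma}\label{lem-many}
For $n\ge2$ and $m\ge1$ there is a real $\binom mn$-nodal hypersurface of degree
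$m$ in $\PP^n$ whose nodes are real and whose real points are Zariski dense in it.
\end{lemma}

\begin{proof}
For $n=2$ take $m$ generic real lines. Let $n\ge3$. For $0\le j<m$, induction
gives a form $g_j(y_1,\dots,y_n)$ of degree $m-j$ with $\binom{m-j}{n-1}$ real
nodes in $\PP^{n-1}$. Put $g_m=1$. We may assume that
\begin{enumerate}
\item[(a)] $g_{j-1}g_{j+1}>0$ at every node of $g_j$, for $0<j<m$;
\item[(b)] $dg_j$ and $dg_{j+1}$ are independent at every common zero of $g_j$
and $g_{j+1}$.
\end{enumerate}
Indeed, scale $g_j$ and choose its coordinates so that $g_j(1,0,\dots,0)=1$ and no
node lies on $y_2=0$. As $\lambda\to0$, the form
$g_j(y_1,\lambda^2y_2,\lambda y_3,\dots,\lambda y_n)$ tends to $y_1^{m-j}$, and
its nodes tend to $(0:1:0:\dots:0)$. Doing this for even $j$, and the same with
$y_1,y_2$ interchanged for odd $j$, we get (a). Generic real projective
transformations close to the identity then give (b).

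For $0<j<m$, let $\gamma_j$ range over a real space of forms of degree $m-j$ on
which evaluation at the nodes of $g_j$ is an isomorphism. Put
$\gamma_0=\gamma_m=0$. For small $t>0$ consider the form
$$F(x,y)=\sum_{j=0}^mt^{j^2}x^j(g_j+t\gamma_j).$$
With $\xi=t^{2j}x$ we have
\begin{equation}\label{eq-psi}
\Psi_j:=\frac{F}{t^{j^2}x^j}=\sum_it^{(i-j)^2}\xi^{i-j}(g_i+t\gamma_i).
\end{equation}
Let $0<j<m$, and work in a real affine chart of $\PP^{n-1}$ around a node $p$ of
$g_j$. By (a), $\xi_p=\sqrt{g_{j-1}(p)/g_{j+1}(p)}$ is real and nonzero. We have
$\Psi_j=g_j+t(\gamma_j+\xi g_{j+1}+\xi^{-1}g_{j-1})+O(t^2)$. The implicit function
theorem, applied to $\nabla_y\Psi_j=t^{-1}\partial_\xi\Psi_j=0$, gives a unique
critical point near each of $(\pm\xi_p,p)$. Both are real and nondegenerate, with
critical values
$$t\big(\gamma_j(p)\pm2\xi_pg_{j+1}(p)+O(t)\big).$$
Divide these values by $t$. A second application of the implicit function theorem
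gives real $\gamma_j$, bounded as $t\to0$, for which all values with the sign $+$
vanish. Those with the sign $-$ are then nonzero. This produces
$\sum_{j=1}^{m-1}\binom{m-j}{n-1}=\binom mn$ real nodes of $F$. They impose
independent conditions, because the derivative of their critical values with
respect to $(\gamma_j)$ is invertible.

Suppose that $F$ has a further singular point $(x,y)$ for a sequence $t\to0$.
Since $F(1,0)\ne0$, we may assume that $|y|=1$ and $y\to y_0$. After passing to a
subsequence, there are two cases.

In the first case, $t^{2j+1}x\to u_0\in\C$ for some $0\le j<m$, where $u_0\ne0$ if
$j>0$. In the coordinate $u=t\xi$, the function \eqref{eq-psi} tends to
$g_j+ug_{j+1}$ near $(u_0,y_0)$. By (b), this function has no singular zero.

In the second case, for some $0<j\le m$ we have $t/\xi\to0$ and, if $j<m$, also
$t\xi\to0$. By \eqref{eq-psi}, $y_0$ is then a node $p$ of $g_j$, so $j<m$. Moreover
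$$0=\xi\partial_\xi\Psi_j=t\xi\big(g_{j+1}(p)+o(1)\big)-t\xi^{-1}\big(g_{j-1}(p)+o(1)\big).$$
Hence $\xi^2\to\xi_p^2$, and the point is one of the critical points found above.
So both cases are impossible.

Finally, a nodal hypersurface in $\PP^n$ is irreducible for $n\ge3$, and ours has
a smooth real point on $x=0$ because $g_0$ has one. Its real points are therefore
Zariski dense.
\end{proof}

\section{Preliminaries for the gluing approach}\label{sec-prelim}

\subsection{Point conditions}
Write $H_d$ for the space of complex sections of $L^d$, and
$\Sigma\subset\PP(H_d)$ for the family of $\delta$-nodal hypersurfaces. Its tangent
space at $[f]$ consists of the sections vanishing at the nodes of $f$, modulo $f$.

A configuration $\bw$ of $h(d)-1-\delta$ points is \emph{admissible} if the space
$V_{\bw}\subset H_d$ of sections vanishing on it has dimension $\delta+1$. A
\emph{solution} for $\bw$ is a point $[f]$ at which $\PP(V_{\bw})$ meets $\Sigma$
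transversally. Equivalently, the singular points of $f\in V_{\bw}$ are exactly
$\delta$ nodes, and the only sections in $V_{\bw}$ which vanish at these nodes are
the multiples of $f$.

Solutions persist under small deformations of $\bw$. Under small real deformations,
a solution stays real or non-real, and real nodes stay real. So it is enough to
construct solutions for admissible configurations, which need not be generic.

\begin{lemma}\label{lem-points}
\leavevmode
\begin{enumerate}
\item For generic $\bw$, every point of $\PP(V_{\bw})\cap\overline\Sigma$ is a
solution. Thus $N^X_{\delta,\C}(d)=\deg\overline\Sigma$.
\item If $L^d$ is very ample, then $N^X_{\delta,\C}(d)\le D(d)^\delta/\delta!$.
\item If some real $\delta$-nodal hypersurface has only real nodes and a Zariski
dense set of real points, then $N^X_{\delta,\R}(d)\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the following dimension count, here and in Section \ref{sec-plans}.
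\begin{itemize}
\item[$(*)$] No member of a family of hypersurfaces of dimension less than $s$
passes through $s$ generic points of $X$.
\end{itemize}
Indeed, the incidence variety has dimension less than $s+s(n-1)=\dim X^s$.

(1) Put $s=h(d)-1-\delta$. By $(*)$, $\PP(V_{\bw})$ misses
$\overline\Sigma\setminus\Sigma$. The incidence variety in $\Sigma\times X^s$ has
dimension $sn$. It is smooth outside the lower-dimensional locus where a marked
point is a node. By generic smoothness, its projection to $X^s$ is \'etale over a
generic $\bw$. This is the required transversality.

(2) On $X^\delta\times\PP(V_{\bw})$ consider the globally generated bundle
$\bigoplus_{i}\mathrm{pr}_i^*J^1L^d\otimes\mathcal O(1)$. Its rank is
$(n+1)\delta$, and its top Chern number is $D(d)^\delta$. Every solution gives
$\delta!$ nondegenerate zeros of the section $(x,[f])\mapsto(j^1f(x_i))_i$. They
persist for a generic nearby section, which has exactly $D(d)^\delta$ zeros.

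(3) Let $f$ define the hypersurface. The space $T$ of sections vanishing at its
nodes has dimension $s+1$. A section vanishing at all real zeros of $f$ is a
multiple of $f$. So we can choose $s$ real zeros $\bw$ with $T\cap V_{\bw}=\C f$.
Then $\bw$ is admissible and $[f]$ is a solution.
\end{proof}

\subsection{Totally real complete intersections}

\begin{lemma}\label{lem-ci}
There is $k_0\ge1$ such that, for every positive multiple $k$ of $k_0$, there are
real sections $s_1,\dots,s_n\in H_k$ whose zero scheme $Z$ consists of $k^nL^n$
distinct points of $U$.
\end{lemma}

\begin{proof}
Let $L^a$ be very ample. Generic real sections $u_1,\dots,u_{n-1}\in H_a$ vanishing
at a given point of $U$ cut out a smooth connected curve $\Gamma$, and
$U'=U\cap\Gamma$ is infinite. Let $g$ be the genus of $\Gamma$ and $J$ its
Jacobian. Choose $b\ge1$ such that $M=L^{ab}|_\Gamma$ has degree $l\ge g$.

Choose $E\in(U')^l$ such that no nonzero holomorphic $1$-form vanishes at all its
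points. The map
$$\varphi:(U')^l\to J(\R),\qquad(x_1,\dots,x_l)\mapsto[x_1+\dots+x_l]-[M]$$
is a submersion at $E$. Its image therefore contains $\varphi(E)+O$ for some
neighbourhood $O$ of zero. Since $J(\R)$ is a compact group, there are arbitrarily
large $N$ with $-N\varphi(E)\in O$. For such $N$, choose $E'$ with
$\varphi(E')=(1-N)\varphi(E)$. Then $E'+(N-1)E$ is a divisor in $|M^N|$ supported
on $U'$.

The Abel--Jacobi map on $\Gamma^{Nl}$ is a submersion at the real point
$(E',E,\dots,E)$. Let $Y$ be the component of its fibre through this point. The
points of $Y$ in $(U')^{Nl}$ are Zariski dense in $Y$. For large $N$ we have
$\dim Y=Nl-g=\dim|M^N|$, so the finite map $Y\to|M^N|$ is onto. A generic member
of $|M^N|$ is reduced. Hence $|M^N|$ contains a reduced divisor supported on $U'$.
By Serre vanishing, for large $N$ it is cut out by a real section $u_n\in H_{k_0}$,
where $k_0=abN$.

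We now have sections $u_i\in H_{a_i}$, with $a_i$ dividing $k_0$, whose zero scheme
$Z_0$ is finite, reduced and contained in $U$. Choose real $v_i\in H_{a_i}$
vanishing nowhere on $Z_0$, and distinct small real numbers $\lambda_j$. Put
$$s_i=\prod_{j=1}^{k/a_i}(u_i-\lambda_jv_i).$$
Each system $u_i=\lambda_{j_i}v_i$, $i=1,\dots,n$, has exactly one zero near each
point of $Z_0$, and no others. These zeros are simple and real. Different systems
have no common zero, since the $v_i$ do not vanish near $Z_0$.
\end{proof}

Fix $c_0$ such that $L^j$ is very ample and has no higher cohomology for all
$j\ge c_0$.

\begin{lemma}\label{lem-jets}
Let $k$ and $Z$ be as in Lemma \ref{lem-ci}, and suppose that
\begin{equation}\label{eq-degree}
d\ge k(m+n)+c_0 .
\end{equation}
Then the map sending a section in $H_d$ to its $m$-jets at all points of $Z$ is
surjective. Its kernel $K$ has no base point outside $Z$.
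\end{lemma}

\begin{proof}
The Koszul resolution of $\mathcal I_Z$ gives $H^1(\mathcal I_Z\otimes L^j)=0$ for
$j\ge nk+c_0$. So for $p\in Z$ and a multi-index $\mu$ with $|\mu|\le m$, some
$\tau\in H_{d-k|\mu|}$ vanishes on $Z\setminus\{p\}$ but not at $p$. The $s_i$ are
local coordinates at each point of $Z$. Ordered by $|\mu|$, the jets of the
sections $s^\mu\tau$ thus form a triangular basis of the target. Finally, $K$
contains $s_i^{m+1}H_{d-k(m+1)}$ for all $i$.
\end{proof}

\section{Block plans for multi-nodal hypersurfaces}\label{sec-plans}

In this section we fix $k$ and $Z$ as in Lemma \ref{lem-ci}, and integers $m\ge2$
and $d$ satisfying \eqref{eq-degree}.

\begin{definition}\label{def-block}
A \emph{block} of degree $m$ and weight $b\ge0$ is a configuration of
$\binom{m+n}n-1-b$ points in $\PP^n$ which is admissible for $b$-nodal hypersurfaces
of degree $m$ and has at least one solution. It is \emph{real} if its points are
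real.
\end{definition}

We assign to each $p\in Z$ a block $\ba_p$ of degree $m$ and some weight $b_p$.

\begin{definition}\label{def-plan}
A \emph{$\delta$-nodal block plan} consists of
\begin{enumerate}
\item a subset $S\subset Z$ which contains every $p$ with $b_p\ne1$ and satisfies
$\sum_{p\in S}b_p=\delta$;
\item a solution $[Q_p]$ for $\ba_p$, for each $p\in S$.
\end{enumerate}
It is \emph{real} if all the $[Q_p]$ are real.
\end{definition}

\begin{example}\label{ex-pencils}
Assign to every $p\in Z$ the real block of weight $1$ from Lemma \ref{lem-pencil}.
The numbers of $\delta$-nodal block plans and of real ones are
$$M=\binom{|Z|}{\delta}\big((n+1)(m-1)^n\big)^\delta\qquad\text{and}\qquad
M_r=\Big(\frac r{m-1}\Big)^{n\delta}M .$$
\end{example}

We identify forms of degree $m$ on $\PP^n$ with the space $\Pi$ of polynomials in
$y=(y_1,\dots,y_n)$ of degree at most $m$. Let $P^{\tp}$ be the degree $m$ part of
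$P\in\Pi$. We call it \emph{smooth} if its gradient vanishes only at the origin.
Let $V_p\subset\Pi$ be the space of polynomials vanishing on $\ba_p$. After applying
a generic real projective transformation to each block, we may assume the following.
\begin{enumerate}
\item[(A)] The points of $\ba_p$ and the nodes of all its solutions $[Q]$ lie in
$\C^n$, and each $Q^{\tp}$ is smooth.
\item[(B)] If $b_p=1$, the map $P\mapsto P^{\tp}$ is injective on $V_p$, and a
generic $P\in V_p$ defines a smooth hypersurface and has smooth $P^{\tp}$.
\end{enumerate}
For (B), note that a pencil with a solution is not contained in the discriminant.
It has finitely many singular members, so only finitely many hyperplanes occur as
components of its members.

\begin{construction}\label{const}
At each $p\in Z$ choose local coordinates $y$ centred at $p$ and a local
trivialization of $L^d$, both compatible with conjugation. We write $p+y$ for the
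point with coordinates $y$. By Lemma \ref{lem-jets} there are linear maps
$\iota_p:\Pi\to H_d$, defined over $\R$, such that $\iota_p(P)$ has $m$-jet $P$ at
$p$ and $m$-jet zero at the other points of $Z$. Put
$\mathcal E=K\oplus\bigoplus_{p\in Z}\Pi$, and for $v=(\kappa,(P_p))\in\mathcal E$ set
$$\Phi_\eps(v)=\kappa+\sum_{p\in Z}\iota_p\big(\eps^mP_p(y/\eps)\big).$$
This is polynomial in $\eps$. It is an isomorphism $\mathcal E\to H_d$ for
$\eps\ne0$, while $\Phi_0(v)=\kappa+\sum_p\iota_p(P_p^{\tp})$. Near $p$ we have,
locally uniformly in $v$ and $\eps$,
\begin{equation}\label{eq-local}
\Phi_\eps(v)(p+y)=\eps^mP_p(y/\eps)+O(|y|^{m+1}).
\end{equation}
Hence the function
$$F_p(v,\eps,y)=\eps^{-m}\Phi_\eps(v)(p+\eps y)$$
extends holomorphically to $\eps=0$, with $F_p(v,0,y)=P_p(y)$.

Let $W=K\oplus\bigoplus_pV_p\subset\mathcal E$ and $s=\dim W-1-\delta$. Choose
generic points $z_1,\dots,z_s\in U$. For small $\eps>0$ define
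$$\bw_\eps=\{p+\eps a:\ p\in Z,\ a\in\ba_p\}\cup\{z_1,\dots,z_s\}.$$
This configuration has $(h(d)-\dim W)+s=h(d)-1-\delta$ points. It lies in $U$ if
all blocks are real.
\end{construction}

\begin{proposition}\label{prop-lift}
Suppose that there is at least one $\delta$-nodal block plan. For small $\eps>0$,
the configuration $\bw_\eps$ is admissible, and there is an injective map from
$\delta$-nodal block plans to solutions for $\bw_\eps$.

If all blocks are real, then a plan is real if and only if its solution is real.
If in addition the $Q_p$ are real with only real nodes, then the solution has only
real nodes.
\end{proposition}

\begin{proof}
\emph{Step 1: the limit of a solution.} For a plan $\pi=(S,([Q_p]))$ put
$$W_\pi=K\oplus\bigoplus_{p\in S}\C Q_p\oplus\bigoplus_{p\notin S}V_p\subset W .$$
Its dimension is $\dim W-\delta=s+1$. By (A) and (B), $\Phi_0$ is injective on
$W_\pi$. Since $U$ is Zariski dense in $X$, the generic points $z_j$ impose
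independent conditions on $\Phi_0(W_\pi)$. So there is a unique point
$[v_\pi]\in\PP(W_\pi)$ such that $\Phi_0(v_\pi)$ vanishes at all $z_j$. By $(*)$, we
can make $[v_\pi]$ avoid any given proper closed subset of $\PP(W_\pi)$. There are
finitely many plans, so we may assume the following for all of them, where
$v_\pi=(\kappa,(P_p))$.
\begin{enumerate}
\item[(i)] For $p\in S$, $P_p$ is a nonzero multiple of $Q_p$.
\item[(ii)] For $p\notin S$, $P_p$ defines a smooth hypersurface and $P_p^{\tp}$ is
smooth.
\item[(iii)] $\Phi_0(v_\pi)$ has no singular zero outside $Z$.
\end{enumerate}
Here (iii) follows from Bertini's theorem, because $\Phi_0(W_\pi)$ contains $K$.

\emph{Step 2: admissibility.} Under $\Phi_\eps$, the point conditions become the
linear equations
$$F_p(v,\eps,a)=0\quad(p\in Z,\ a\in\ba_p),\qquad\Phi_\eps(v)(z_j)=0\quad(1\le j\le s)$$
on $\mathcal E$. At $\eps=0$, the equations of the first group are independent and
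define $W$. Those of the second group are independent on $W$, since they are
independent on $W_\pi$. Thus the solution spaces $V_\eps\subset\mathcal E$ form a
holomorphic family of subspaces of dimension $\delta+1$ near $\eps=0$. In
particular, $\bw_\eps$ is admissible. Note that $V_0\cap W_\pi=\C v_\pi$.

\emph{Step 3: the nodes.} List the nodes of the $Q_p$ as $y_1^0,\dots,y_\delta^0$,
where $y_i^0$ is a node of $Q_{p_i}$. Consider the equations
\begin{equation}\label{eq-nodes}
F_{p_i}(v,\eps,y_i)=0,\qquad\nabla_yF_{p_i}(v,\eps,y_i)=0\qquad(1\le i\le\delta)
\end{equation}
in the $(n+1)\delta$ unknowns $[v]\in\PP(V_\eps)$ and $y_1,\dots,y_\delta\in\C^n$.
At $\eps=0$ they hold at $([v_\pi],(y_i^0))$.

Suppose that $v'=(\kappa',(P_p'))\in V_0$ satisfies $P'_{p_i}(y_i^0)=0$ for all $i$.
Since $[Q_p]$ is a solution for $\ba_p$, we get $P'_p\in\C Q_p$ for $p\in S$. Hence
$v'\in V_0\cap W_\pi=\C v_\pi$. So evaluation at the nodes is an isomorphism
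$V_0/\C v_\pi\to\C^\delta$. The Jacobian of \eqref{eq-nodes} is block triangular,
with this isomorphism and the Hessians at the nodes on the diagonal, and is
therefore invertible.

The implicit function theorem gives a unique continuation
$([v_\pi(\eps)],(y_i(\eps)))$. Put $f_\eps=\Phi_\eps(v_\pi(\eps))$, where
$v_\pi(\eps)\to v_\pi$. The diagonal blocks stay invertible for small $\eps$. So
$f_\eps$ has nodes at the $\delta$ points $p_i+\eps y_i(\eps)$, and the only sections
in $V_{\bw_\eps}$ vanishing there are the multiples of $f_\eps$.

\emph{Step 4: there are no other singular points.} Suppose that $f_\eps$ has a
further singular zero $x_\eps$ for a sequence $\eps\to0$. We may assume that
$x_\eps$ converges. The limit is a singular zero of $\Phi_0(v_\pi)$, so by (iii) it
is a point $p\in Z$. Write $x_\eps=p+u_\eps$.

If $u_\eps/\eps$ has a convergent subsequence, its limit is a singular zero of
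$P_p$, and hence one of the $y_i^0$. But $F_p(v_\pi(\eps),\eps,\cdot)$ has only one
critical point near $y_i^0$, namely $y_i(\eps)$. This is a contradiction.

Otherwise $t=|u_\eps|$ satisfies $t\to0$ and $\eps/t\to0$. By \eqref{eq-local},
$t^{-m}f_\eps(p+ty)$ tends to $P_p^{\tp}(y)$ locally uniformly on $\C^n$. Then the
gradient of $P_p^{\tp}$ vanishes at a limit point of the unit vectors $u_\eps/t$.
This contradicts (A) or (ii). So $[f_\eps]$ is a solution for $\bw_\eps$.

\emph{Step 5: injectivity and reality.} By (i) and (ii), the point $[v_\pi]$
determines $\pi$. Different plans thus give different solutions for small $\eps$.
Suppose that all blocks are real. Then all our equations are defined over $\R$. If
$\pi$ is real, uniqueness shows that $[v_\pi]$ and $[f_\eps]$ are real, and that
$y_i(\eps)$ is real whenever $y_i^0$ is. If $\pi$ is not real, then $[v_\pi]$ is not
real, and neither is $[f_\eps]$ for small $\eps$.
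\end{proof}

\section{Asymptotics and lower bounds from counts of block plans}\label{sec-asympt}

\begin{proof}[Proof of Theorem \ref{thm-max}]
We take $c$ small. Then $\eta$ is small and, since $\delta\ge1$, the degree $d$ is
large. The upper bound is Lemma \ref{lem-points}(2). Below, the constants $C_i$
depend only on $X$, $L$ and $U$.

Let $k$ be the least multiple of $k_0$ with $k\ge\eta d$. Since
$\eta d=(\delta d)^{1/(n+1)}\ge1$, we have $k\le(k_0+1)\eta d$. Put
$m=\lfloor(d-c_0)/k\rfloor-n$. Then \eqref{eq-degree} holds, and
\begin{equation}\label{eq-km}
k(m-1)\ge d-c_0-(n+2)k\ge(1-C_1\eta)d .
\end{equation}
In particular $m\ge2$. Moreover $|Z|=k^nL^n\ge(\eta d)^n=\delta/\eta$. So the number
$M$ of plans in Example \ref{ex-pencils} satisfies
\begin{equation}\label{eq-M}
M\ge\frac{\big((1-\eta)(n+1)L^nk^n(m-1)^n\big)^\delta}{\delta!}
\ge(1-C_2\eta)^\delta\,\frac{D(d)^\delta}{\delta!},
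\end{equation}
where we used \eqref{eq-km} and $1/d\le\eta$. Take $r=m-1$ in Lemma
\ref{lem-pencil}. Then all plans are real, and the node of each $Q_p$ is real
because it is unique. Proposition \ref{prop-lift} gives $M$ real solutions with
real nodes for $\bw_\eps\subset U$. They persist for a generic real $\bw$ close to
$\bw_\eps$.

For the last assertion, note that $\delta\eta\to0$ if $\delta=o(d^{n/(n+2)})$.
\end{proof}

The same count controls the real solutions from above.

\begin{proof}[Proof of Theorem \ref{thm-range}]
Keep $k$ and $m$ from the previous proof, but let $r$ be arbitrary in Lemma
\ref{lem-pencil}. Write $N=N^X_{\delta,\C}(d)$. For a generic real $\bw$ close to
$\bw_\eps$, Proposition \ref{prop-lift} gives $M_r$ real solutions with real nodes
and $M-M_r$ non-real solutions. Both real counts in the theorem therefore lie
between $M_r$ and $M_r+N-M$. By \eqref{eq-M} and Lemma \ref{lem-points}(2), we have
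$0\le N-M\le C_2\delta\eta N$. So both proportions differ from
$(r/(m-1))^{n\delta}$ by at most $C_2\delta\eta$.

We can choose $r$ such that $r/(m-1)$ is within $2/(m-1)$ of $\rho^{1/(n\delta)}$.
Then $(r/(m-1))^{n\delta}$ is within $2n\delta/(m-1)$ of $\rho$. Finally,
$1/(m-1)\le C_3\eta$ by \eqref{eq-km}.
\end{proof}

For a positive density of nodes, we use blocks of all weights.

\begin{proof}[Proof of Theorem \ref{thm-density}]
Since $D(d)/h(d)\to(n+1)!$, Stirling's formula gives
\begin{equation}\label{eq-stirling}
\frac1{h(d)}\log\frac{D(d)^{\delta_d}}{\delta_d!}\longrightarrow
\alpha\log\frac{e\,(n+1)!}{\alpha}.
\end{equation}
With Lemma \ref{lem-points}(2), this proves the upper bound.

Put $v_m=(m+n)^n/n!$ and $\nu(m,b)=N^{\PP^n}_{b,\K}(m)$. Consider the set
$$\mathcal P=\left\{\Big(\frac b{v_m},\frac{\log\nu(m,b)}{v_m}\Big):\
m\ge2,\ b\ge0,\ \nu(m,b)\ge1\right\}\subset\R^2 .$$
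Each of its points comes from a block of degree $m$ and weight $b$ with $\nu(m,b)$
solutions. For $\K=\R$ the block is real, and we use only real solutions with real
nodes. By Lemma \ref{lem-points}(2), $\mathcal P$ is bounded. It contains $(0,0)$.
It contains a point with positive ordinate by Lemma \ref{lem-pencil}, and points
with abscissa arbitrarily close to $1$ by Lemmas \ref{lem-many} and
\ref{lem-points}(3). Hence
$$\sigma_\K(\alpha)=\sup\{\beta:\ (\alpha,\beta)\in\operatorname{Conv}\mathcal P\}$$
is finite, positive and concave on $(0,1)$, and therefore continuous. For $\PP^n$ we
have $\log\nu(d,\delta_d)\le v_d\,\sigma_\K(\delta_d/v_d)$ and $v_d\sim h(d)$. So the
upper limit for $\PP^n$ is at most $\sigma_\K(\alpha)$.

For the lower bound, we fix $m$ and let $d\to\infty$. Let $k$ be the largest multiple
of $k_0$ satisfying \eqref{eq-degree}. Then $k\sim d/(m+n)$, and so
\begin{equation}\label{eq-Z}
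|Z|\sim h(d)/v_m .
\end{equation}

We first apply this to $X=\PP^n$, with the same block at every point and $S=Z$.
Proposition \ref{prop-lift} gives $\nu(d,|Z|b)\ge\nu(m,b)^{|Z|}$. By \eqref{eq-Z},
for each $(\alpha',\beta')\in\mathcal P$ and every large $d$ there is thus a point
of $\mathcal P$ of degree $d$ with abscissa $\alpha'+o(1)$ and ordinate at least
$\beta'-o(1)$.

Now let $X$ be arbitrary, and let $\beta<\sigma_\K(\alpha)$. Choose finitely many
points of $\mathcal P$, with abscissae on both sides of $\alpha$, whose least concave
majorant exceeds $\beta$ at $\alpha$. This property survives moving the points
slightly and raising their ordinates. By the previous paragraph, we may assume that
they all have the same degree $m$. Let $b_i$ be their weights, and put
$\nu_i=\nu(m,b_i)$ and $B=\sum_ib_i$.

By \eqref{eq-Z}, $\delta_d/((|Z|-B)v_m)\to\alpha$. So for large $d$ there are real
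numbers $\lambda_i\ge0$ with
$$\sum_i\lambda_i=|Z|-B,\qquad\sum_i\lambda_ib_i=\delta_d,\qquad
\sum_i\lambda_i\log\nu_i\ge\beta\,(|Z|-B)\,v_m .$$
Assign the $i$-th block to $\lfloor\lambda_i\rfloor$ points of $Z$, and include all
these points in $S$. At least $B$ points remain. To them we assign the block of
Lemma \ref{lem-pencil} with $r=m-1$. The number of missing nodes is
$\delta_d-\sum_i\lfloor\lambda_i\rfloor b_i$, which lies between $0$ and $B$, and we
add that many of the remaining points to $S$. Proposition \ref{prop-lift} and
\eqref{eq-Z} give
$$\log N^X_{\delta_d,\K}(d)\ge\sum_i\lfloor\lambda_i\rfloor\log\nu_i\ge(\beta-o(1))\,h(d).$$
Letting $\beta\to\sigma_\K(\alpha)$ proves the lower bound, and with it the existence
of the limit for $\PP^n$.

Finally, apply Theorem \ref{thm-max} to $\PP^n$ with small $\alpha$. Here
$\eta\to(\alpha/n!)^{1/(n+1)}$, so \eqref{eq-stirling} yields
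$\sigma_\K(\alpha)\ge\alpha\log(e\,(n+1)!/\alpha)-O(\alpha^{1+1/(n+1)})$.
\end{proof}

\end{document}
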